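\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fj}{\mathfrak j}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{#1.}}
\DeclareMathOperator{\supp}{supp}

\title[The collision of two compactons]{The collision of two compactons for a quasilinear KdV equation with degenerate dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a global solution of a degenerate KdV equation that describes the collision of two compactons with nearly equal speeds. Both waves survive, and they separate for all later times. Unlike nearly equal solitons, they do not exchange their speeds. As the difference of the incoming speeds tends to zero, the rebound multiplies it by an explicit constant $R=4.786\dots$, which is determined by the equation $Y'''=-Y$.
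\end{abstract}

\maketitle

\section{Introduction}

\subsection{The equation}
This article concerns non-negative solutions of
\begin{equation}\label{QdV}
u_t+\left(u(uu_x)_x+u^3\right)_x=0 .
\end{equation}
The equation belongs to the Hamiltonian family of Cooper, Shepard and Sodano~\cite{CSS}, and its Cauchy problem was studied by Germain, Harrop-Griffiths and Marzuola~\cite{GHM2}. We use the unknown $w(t,x)=u(t/\sqrt2,x/\sqrt2)^2$, which satisfies
\begin{equation}\label{weq}
w_t+j_x=0,\qquad j=(w^2)_{xx}-\tfrac52w_x^2+\tfrac32w^2 .
\end{equation}
Equivalently, $w_t+2wb_x+w_xb=0$ with $b=w_{xx}+w$. The equation is invariant under $w\mapsto cw(ct,x)$, and it formally conserves the mass and the energy
\[
M=\int w\,dx,\qquad H=\int e\,dx,\qquad e=\tfrac12(w_x^2-w^2).
\]

\subsection{Compactons and their collisions}
For every $c>0$ the equation \eqref{weq} has the traveling wave
\[
cQ(x-ct),\qquad Q(x)=(1+\cos x)\one_{|x|\le\pi}.
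\]
These \emph{compactons} minimize the energy at fixed mass~\cite{GHM1}. Two of them do not interact until they touch, so for $\delta>0$,
\begin{equation}\label{incoming}
Q(x-\pi-t)+(1+\delta)Q\big(x+\pi-(1+\delta)t\big)
\end{equation}
is an exact solution for $t\le0$.

Compactons were introduced by Rosenau and Hyman~\cite{RH} for the related $K(m,n)$ equations. They observed numerically that these waves emerge from a collision almost unchanged. Collisions have since been simulated many times; see~\cite{MCCS} for the Hamiltonian family and~\cite{Hyman} for a recent account. To our knowledge none has been described rigorously.

Even the existence of solutions is an obstacle. The local theory of~\cite{GHM2} requires $w$ to vanish faster than cubically at the edge of its support, whereas $Q$ vanishes quadratically. The construction of solutions near a compacton is raised there as a question. Weak solutions of a different degenerate KdV equation were found in~\cite{AW}, and a degenerate Schr\"odinger equation was solved locally in~\cite{HM}. Ill-posedness results for degenerate equations appear in~\cite{ASWY,JO}.

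\medskip
\noindent\textbf{Question:} Can the solution \eqref{incoming} be continued past $t=0$, and what comes out of the collision?
\medskip

We consider nearly equal speeds, $\delta\ll1$. For linear dispersion this regime is well understood. We refer to LeVeque~\cite{LeV} for KdV, to Mizumachi~\cite{Miz} and Martel and Merle~\cite{MM2} for generalized KdV, and to Pilod and Valet~\cite{PV} for the Zakharov--Kuznetsov equation. In each case the waves repel and exchange their speeds to leading order, so that the collision is elastic in the limit $\delta\to0$. We show that the compactons of \eqref{QdV} behave differently.

\subsection{Energy solutions and the main result}
By a \emph{weight} we mean a function $\phi(t,x)$ with $\phi_x\ge0$ such that, locally uniformly in time, $\phi=0$ for $x\ll0$ and $\phi_x=0$ for $x\gg0$. We require $\phi$ and all its $x$-derivatives to be locally Lipschitz.

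\begin{df}\label{df:sol}
An \emph{energy solution} is a continuous function $w\ge0$ on $[0,\infty)\times\R$, bounded in $H^1\cap L^1$, with the following properties.
\begin{enumerate}
\item It solves \eqref{weq} in the sense of distributions, and $H(w(t))\le H(w(0))$.
\item We have $w_{xx}\in L^2_{\rm loc}(\{w>0\})$, and $\one_{w>0}(ww_{xx}^2+w^{-1/2}w_x^4)$ is locally integrable on $[0,\infty)\times\R$.
\item For $t_1=0$ and almost every $t_1>0$, all $t_2>t_1$ and all weights $\phi$,
\begin{equation}\label{LEI}
\Big[\int\phi e\,dx\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\phi_te-\one_{w>0}\mc Q_\phi\big)\,dx\,dt,
\end{equation}
where
\[
\mc Q_\phi=\phi_x\big(3ww_{xx}^2+\tfrac72w^2w_{xx}+w^3\big)+\phi_{xx}\big(2ww_xw_{xx}-\tfrac13w_x^3+\tfrac32w^2w_x\big).
\]
\end{enumerate}
\end{df}

Smooth solutions satisfy $e_t=(w_xw_t+wb^2)_x$. This gives equality in \eqref{LEI}, because
\begin{equation}\label{Qphi}
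\int\mc Q_\phi=\int\phi_xwb^2+(\phi_xw_x)_x\,j .
\end{equation}
Energy solutions conserve the mass and belong to $C([0,\infty);L^2\cap L^\infty)$. By the chain rule, the corresponding $u$ solves \eqref{QdV} on the set where it is positive.

To state our result, let $Y$ solve $Y'''=-Y$ with $Y(0)=Y'(0)=0$ and $Y''(0)=1$:
\[
Y(s)=\tfrac13\Big(e^{-s}-2e^{s/2}\cos\big(\tfrac{\sqrt3}2s+\tfrac\pi3\big)\Big).
\]
Its first positive zero is $s_*=4.233\dots$, where $Y'(s_*)=-4.80\dots$ and
\[
R:=-Y''(s_*)=4.786\dots .
\]
Let $D=Y'$ on $[0,s_*]$, and continue $D$ with slope $-R$ for $s>s_*$. Finally, set
\[
\ell=\log(1/\delta),\qquad\tau=(\pi\ell^2/2)^{1/3}.
\]

\begin{thm}\label{thm:main}
For every sufficiently small $\delta>0$ there are a global energy solution $w$, equal to \eqref{incoming} at $t=0$, and points $x_\pm(t)$ with the following properties. Put
\[
c_\pm(t)=\frac1{2\pi}\int_{|x-x_\pm(t)|<\pi}w\,dx,\qquad \mc R(t)=w(t)-\sum_\pm c_\pm(t)Q(\cdot-x_\pm(t)).
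\]

\emph{(i) Rebound.} Let $K\ge5$ and $\delta\le\delta_0(K)$. For $0\le s=t/\tau\le K$ we have $\|\mc R\|_{H^1}\lesssim\delta$ and
\begin{align*}
c_\pm(t)&=1+\tfrac\delta2\mp\tfrac\delta2\big(D'(s)+O(\ell^{-1/9})\big),\\
x_\pm(t)&=\pm\pi+\big(1+\tfrac\delta2\big)t\mp\tfrac{\delta\tau}2\big(D(s)+O(\ell^{-1/9})\big),\\
w(t,t)&=\tfrac{\pi\delta}\tau\big(Y(s)\one_{s\le s_*}+O(\ell^{-1/9})\big),
\end{align*}
with constants depending only on $K$. In particular,
\[
c_+-c_-=\big(R+O(\ell^{-1/9})\big)\delta\qquad\text{for } s_*\le s\le K .
\]

\emph{(ii) Survival.} For all $t\ge5\tau$ we have $|c_\pm-1|\lesssim\delta^{1/2}$ and
\[
\|\mc R\|_{H^1}+\delta\lesssim c_+-c_-,\qquad x_+-x_--2\pi\gtrsim\delta t .
\]
\end{thm}

\begin{rem}
An elastic collision would give $R=1$. The energy of two compactons is $-\pi(c_+^2+c_-^2)$, so the pair loses $(\frac\pi2(R^2-1)+o(1))\delta^2$ in the rebound. It is this loss that makes the waves leave faster than they came.
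\end{rem}

\begin{rem}
Uniqueness of energy solutions is not known, and we do not claim that every continuation of \eqref{incoming} behaves in this way. We prove (i) and (ii) for \emph{every} energy solution whose data is \eqref{incoming} lifted at the point of contact by a suitable, arbitrarily small bump (Theorem~\ref{thm:lifted}). The solution above is a limit of these.
\end{rem}

\begin{rem}
The sharp law is proved up to any fixed multiple of the duration $s_*\tau$ of the contact. For later times we prove only the bounds in (ii). In particular, we do not identify the limits of $c_\pm$ as $t\to\infty$.
\end{rem}

\subsection{Strategy of the proof}
We work in the frame of speed $1$.

\step{The formal law} Let $\alpha$ be the height of $w$ at the point of contact, and let $d$ be the overlap of the two compactons. Mass passes from the rear wave to the front one at the rate $\alpha$, so $\ddot d=-\alpha/\pi$.

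The waves are joined by a neck in which $u:=\sqrt w\approx\sqrt{\alpha+x^2/2}$. Its length in the coordinate $\int dx/u$ is $S\approx\sqrt2\,\ell$. We have $u_t+A_x=0$ with $A=u(b-1)$, so in this coordinate $A$ is affine with slope $-\dot\alpha/2$. Radiation only travels to the left, so $A$ nearly vanishes at the front end of the neck. The overlap is the excess jump of $w_x$ across the neck, which gives
\[
d=\int A\,\frac{dx}u=\frac{S^2}4\dot\alpha .
\]
Thus $\tau^3\dddot\alpha=-\alpha$ until $\alpha$ returns to zero.

\step{Radiation} In Section~\ref{sect:tech} we control the radiation on each compacton by a virial estimate in the spirit of Martel and Merle~\cite{MM1}. The weight is chosen so that the quadratic form is that of the Legendre operator. It degenerates at the edges, where the solution may be fully nonlinear, and these can then be cut off.

\step{The neck} In Section~\ref{sect:rebound} we justify the formal law. The main tool is a version of Kato's smoothing estimate~\cite{Kato} whose weight is the coordinate $\int dx/u$. All estimates are scale invariant as $t\to0$, which allows us to start from the instant of contact.

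\step{Separation} Once the neck has closed, the solution in the gap is not a perturbation of anything explicit. A further transfer of mass to the front would release energy, and this could drive more transfer. In Section~\ref{sect:sep} we exclude such a runaway by a large-data bound for the mass flux, in which the value of the constant matters.

\section{Some technical estimates}\label{sect:tech}

\subsection{Perturbations of compactons}
From now on we use the frame of speed $1$. Let $W$ be a sum of translates of $Q$ whose supports have disjoint interiors. For an energy solution $w$ put
\[
v=w-W,\qquad\beta=b-1,\qquad\fe=\tfrac12(v_x^2-v^2)+w\one_{W=0}.
\]
Then $v_t+\fj_x=0$, where
\begin{equation}\label{flux}
\fj=j-w=(2Wv+v^2)_{xx}-5W'v_x+(3W-1)v-\tfrac52v_x^2+\tfrac32v^2 .
\end{equation}
Moreover $e+w=\fe+(W'v)_x+e(W)+W$.

Let $\Omega$ be the part of the interior of $\supp W$ where $w>0$. There $\beta=v_{xx}+v$ and $\fj_x=2w\beta_x+w_x\beta$. Hence, for $f\in H^1$ supported in $\Omega$,
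\begin{equation}\label{test}
\int fv_t=\int(2wf_x+w_xf)\beta .
\end{equation}
If $\phi$ is a weight and $\phi_x$ is supported in $\Omega$, then in the integrated sense of \eqref{LEI},
\begin{equation}\label{rel}
\begin{gathered}
\frac d{dt}\int\phi\fe\le\int\phi_t\fe-\mc D_\phi,\\
\mc D_\phi=\int3\phi_xw\beta^2-2\phi_xwv\beta+(2\phi_{xx}w+\phi_xw_x)v_x\beta .
\end{gathered}
\end{equation}
Indeed, add to \eqref{LEI} the equation tested against $\phi+\phi_xW'$. By \eqref{Qphi} and the identity $j=2wb-\frac12w_x^2-\frac12w^2$, we obtain $\mc D_\phi=\int\phi_xw\beta^2+(\phi_xv_x)_x\fj$. Now use \eqref{test} with $f=\phi_xv_x$.

We will also use that, if $\int_J(w_x^2+w)\le X$ on a possibly infinite interval $J$, then
\begin{equation}\label{vac}
\sup_Jw\lesssim X^{2/3}+X/|J| .
\end{equation}

\subsection{Modulation parameters}
Consider one of the compactons in $W$, and translate its support to $I=[-\pi,\pi]$. In the rest of this section integrals are over $I$ unless stated otherwise, and $f_L=f(-\pi)$, $f_R=f(\pi)$. Let
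\[
U=\cos(x/2),\qquad V=\sin(x/2),\qquad\text{so that } Q=2U^2,\quad Q'=-2UV .
\]
To $f\in H^1(I)$ we associate
\[
m=\frac1{2\pi}\int f,\quad\kappa=\frac3{16}\int Uf,\quad\xi=\frac38\int Vf,\quad r=f-\kappa Q+\xi Q' .
\]
Then $\int Ur=\int Vr=0$ and $|m-\kappa|\lesssim\|r\|_{L^2}$.

\begin{lem}\label{lem:coer}
Let $B_0(f)=\int f_x^2-f^2$. Then
\begin{align}
B_0(f)&=B_0(r+\kappa Q)-2\xi(f_R-f_L),\label{B0id}\\
B_0(r+\kappa Q)&\ge c\|r\|_{H^1}^2-2\pi m^2-C(f_L^2+f_R^2).\label{B0coer}
\end{align}
\end{lem}

\begin{proof}
The identity is an integration by parts. Let $f_1=r+(\kappa-m)Q$. Then $\int f_1=\int Vf_1=0$, $\|r\|_{H^1}\lesssim\|f_1\|_{H^1}$ and $B_0(r+\kappa Q)=B_0(f_1)-2\pi m^2$. By Wirtinger's inequality, $B_0\ge0$ on the functions in $H^1_0$ with mean zero, and it vanishes only on multiples of $\sin x$. These are excluded by orthogonality to $V$, so $B_0$ is coercive by compactness. We reduce to this case by subtracting from $f_1$ multiples of two fixed functions.
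\end{proof}

Let $0<\nu\ll1$ and $0<\rho\le1$. We say that $v$ has \emph{size $(\nu,\rho)$} on $[t_1,t_2]\times I$ if, at these times, $v$ and its parameters satisfy
\[
\|v\|_{H^1(I)}\le\nu\rho^{3/2},\qquad|v_L|+|v_R|+|m|+|\kappa|+|\xi|\le\nu\rho^2 .
\]
We then put $\epsilon=\nu^{1/4}\rho$. Let $\chi$ be a smooth cutoff on $I$ at scale $\epsilon$, which vanishes within distance $\epsilon$ of $\pm\pi$ and equals $1$ beyond distance $2\epsilon$. Note that $|v|\le Q/2$ on $\supp\chi$, and that $|v|\lesssim\nu\rho^2$ where $\chi\neq1$.

\begin{lem}\label{lem:mod}
If $v$ has size $(\nu,\rho)$, then the relations
\[
2\pi\dot m=v_L-v_R,\qquad|\dot\kappa|+|\dot\xi-m|\lesssim\|r\|_{L^2}+|v_L|+|v_R|
\]
hold after integration over $[t_1,t_2]$, up to errors $O(\nu^{9/8}\rho^2(\rho+t_2-t_1))$.
\end{lem}

\begin{proof}
Put $\Lambda f=2Qf'+Q'f$ and $\la f,v\ra=\int fv-f_xv_x$. For a fixed smooth $f$ we claim that
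\begin{equation}\label{low}
\frac d{dt}\int\chi^2fv=\la\Lambda f,v\ra+O(\nu^{9/8}\rho^2),\qquad\int(1-\chi^2)fv=O(\nu^{5/4}\rho^3).
\end{equation}
The second bound is immediate. In the first, the linear terms give $\la\Lambda(\chi^2f),v\ra$. The function $\Lambda(\chi^2f)-\Lambda f$ is bounded in $C^1$ and vanishes where $\chi=1$, so removing $\chi$ costs $O(\epsilon^{1/2}\nu\rho^{3/2})$. The quadratic terms in \eqref{flux} contribute $O(\epsilon^{-3/2}\nu^2\rho^{7/2})$. This proves \eqref{low}.

Now $\Lambda1=Q'$, $\Lambda U=2UQ'$ and $\Lambda V=4U^3-2U$. We have $\la Q',v\ra=v_L-v_R$. If $f_L=f_R=0$, then
\begin{equation}\label{pair}
\la f,v\ra=\la f,r\ra+\kappa\int f .
\end{equation}
Since $\int\Lambda U=0$ and $\int\Lambda V=\frac83$, the lemma follows on integrating by parts in $\la f,r\ra$.
\end{proof}

\subsection{The virial estimate}

\begin{prop}\label{prop:virial}
Suppose that $v$ has size $(\nu,\rho)$ on $[t_1,t_2]\times I$, where $t_1$ is allowed in \eqref{LEI}. Let $\mc E=\int_\pi^\infty\fe$. Then
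\begin{multline*}
c\|r(t_2)\|_{L^2}^2+c\int_{t_1}^{t_2}\Big(\|r\|_{L^2}^2+\|\beta-\kappa\|_{L^2(-3,3)}^2\Big)dt+\mc E(t_2)-\mc E(t_1)\\
\le C\int\big((x+\pi)^2r_x^2+r^2\big)(t_1)+C\sum_{t=t_1,t_2}\big(v_R^2+|\xi v_R|\big)\\
+C\int_{t_1}^{t_2}\big(v_L^2+v_R^2+|\kappa v_R|\big)dt+C\nu^{17/8}\rho^4(\rho+t_2-t_1).
\end{multline*}
\end{prop}

\begin{proof}
Let $\phi$ be the weight with $\phi_x=\frac12\chi^2U$, so that $\phi=1+V+O(\epsilon^2)$ on $I$. Define
\[
F=\int_\R\phi\fe-\frac14\int\chi^2Vv^2+\frac3{16}\int\chi^2Uv\int\chi^2Vv+\frac1{4\pi}\Big(\int\chi^2v\Big)^2 .
\]

\step{The derivative of $F$} We call terms of size $O(\nu^{17/8}\rho^4)$ negligible. By \eqref{test} and \eqref{rel}, the derivative of the first two terms of $F$ is at most
\[
-3\int\phi_xw\beta^2+\int(\Xi_1+\Xi_2)\beta .
\]
Here the linear and quadratic parts satisfy
\begin{align*}
\Xi_1&=\chi^2UQv-\tfrac12\Lambda(\chi^2U)v_x-\tfrac12\Lambda(\chi^2Vv)=\chi^2Uv-2Q\chi\chi'(Uv_x+Vv),\\
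|\Xi_2|&\lesssim\chi|vv_x|+\chi(1+|\chi'|)v^2+\chi^2Uv_x^2 .
\end{align*}
Integrating by parts, $\int\Xi_1\beta=\la Uv,v\ra+O(\epsilon\nu^2\rho^3+\epsilon^{1/2}\nu^2\rho^{7/2})$, and the error is negligible.

Put $\mc B=\|\chi U^{3/2}(\beta-\kappa)\|_{L^2}$. On $\supp\chi$ we have
\[
U^{-3/2}|v|\lesssim\epsilon^{-3/2}\nu\rho^2,\qquad\chi U^{-1/2}|v_x|\lesssim\epsilon^{-3/2}\mc B+\epsilon^{-1}\nu\rho^{3/2};
\]
for the second bound, integrate the derivative of $\chi U^{-1/2}v_x$. Hence
\[
\Big|\int\Xi_2(\beta-\kappa)\Big|\lesssim\nu^{5/8}\mc B^2+\nu^{3/2}\rho^2\mc B,
\]
while $\kappa\int\Xi_2$ is negligible. Next write $\beta^2=(\beta-\kappa)^2+2\kappa\beta-\kappa^2$, and note that $\phi_xQ=\chi^2U^3$. Using \eqref{low} for the last two terms of $F$, we find that $\dot F\le-\mc B^2+T$ up to negligible terms, where
\begin{multline*}
T=-6\kappa\la U^3,v\ra+8\kappa^2+\la Uv,v\ra\\+\xi\la UQ',v\ra+\kappa\la4U^3-2U,v\ra+m(v_L-v_R).
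\end{multline*}
Since $Uv+\xi UQ'=Ur+2\kappa U^3$, the terms with $U^3$ cancel. We apply \eqref{pair}, with $\int U=4$ and $\la U,r\ra=\frac12(v_L+v_R)$, and obtain
\[
T=-\int U\big(r_x^2-\tfrac78r^2\big)+\tfrac14(v_L^2+v_R^2)-2\kappa v_R+(m-\kappa)(v_L-v_R).
\]

\step{The dissipation is coercive} In the variable $V$, the operator $-U^{-1}\partial_xU\partial_x$ is one quarter of the Legendre operator. Its eigenvalues are $0,\frac12,\frac32,\dots$, and its first two eigenfunctions are $1$ and $V$. Write $r=\gamma V+f$ with $f\perp1,V$ in $L^2(U\,dx)$, and let $N=\int Uf_x^2$. Then
\[
\int U\big(r_x^2-\tfrac78r^2\big)\ge\tfrac5{12}N-\tfrac12\gamma^2 .
\]
We have $\int U^2f_x=0$, so the condition $\int Vr=0$ gives $\pi\gamma=-2\int U(1-U)f_x$. As $\int U(1-U)^2=\frac{20}3-2\pi<\frac12$, it follows that $\gamma^2\le2N/\pi^2$. The form therefore controls $\int U(r_x^2+r^2)$, and hence $\|r\|_{L^2}^2$. We conclude that
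\begin{equation}\label{Fdot}
\dot F+\mc B^2+c\|r\|_{L^2}^2\lesssim v_L^2+v_R^2+|\kappa v_R|+\nu^{17/8}\rho^4 .
\end{equation}

\step{The functional is coercive} Let
\[
B(f)=\int(1+V)f_x^2-\big(1+\tfrac32V\big)f^2+\frac1{2\pi}\Big(\int f\Big)^2 .
\]
The associated bilinear form satisfies $B(Q,f)=-\int Vf$ and $B(Q',f)=\frac12\int Uf+2f_R$. Consequently
\begin{equation}\label{Fval}
F=\tfrac12B(r)+\phi(\pi)\mc E-2\xi v_R+O(\nu^{9/4}\rho^5).
\end{equation}
The proposition follows from \eqref{Fdot} and \eqref{Fval} once we show that $B(r)\ge c\|r\|_{L^2}^2-Cv_R^2$. By subtracting a multiple of a fixed smooth function, we may assume that $r_R=0$.

If $f_R=0$, put $\vartheta=(x+\pi)/4$ and $f_1=\sqrt{1+V}f=\sqrt2\sin\vartheta\,f$. Then
\[
4B(f)\ge\int_0^{\pi/2}(\partial_\vartheta f_1)^2+\frac{4f_1^2}{\sin^2\vartheta}-25f_1^2\,d\vartheta .
\]
The Dirichlet eigenfunctions of $-\partial_\vartheta^2+4/\sin^2\vartheta$ on $(0,\pi/2)$ are $\sin^p\vartheta\,C_n^p(\cos\vartheta)$, where $C_n^p$ is a Gegenbauer polynomial, $n$ is odd, and $p>2$ solves $p(p-1)=4$. The eigenvalues are $(p+n)^2$, so the second exceeds $25$. Thus $B(f)\gtrsim\|f\|_{L^2}^2$ on a hyperplane of $\{f_R=0\}$.

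Now $f_0=Q-Q'$ has $B(f_0)=-\frac{16}3$ and $B(f_0,r)=0$. Choose $\gamma$ so that $r+\gamma f_0$ lies in the hyperplane. Then $B(r)=B(r+\gamma f_0)+\frac{16}3\gamma^2\gtrsim\|r\|_{L^2}^2$.
\end{proof}

\section{The rebound}\label{sect:rebound}

\subsection{The initial data}
In this section
\[
W=(1-\cos x)\one_{|x|\le2\pi},\qquad I_-=[-2\pi,0],\qquad I_+=[0,2\pi].
\]
Fix $0\le\theta\in C_c^\infty(-1,1)$ with $\theta(0)=1$. For $0<\sigma\le1$ set
\[
\bar t=t+\sigma,\qquad a(t)=\delta\bar t^{\,2}/\ell^2,\qquad\rho(t)=\min(\bar t,1),
\]
and consider the data
\begin{equation}\label{data}
w(0)=W+\delta\one_{x<0}W+a(0)\theta(x/\sigma).
\end{equation}

\begin{thm}\label{thm:lifted}
Every energy solution with data \eqref{data} satisfies \emph{(i)} and \emph{(ii)} of Theorem~\ref{thm:main}, uniformly in $0<\sigma\le1$.
\end{thm}

We prove (i) in this section and (ii) in the next. Here $t\le K\tau$ and constants may depend on $K$, so that $\bar t^{\,3}\lesssim\ell^2$ and $a\bar t\lesssim\delta\rho^3$. We write $A\lessapprox B$ if $A\le C\ell^CB$. Let
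\[
\alpha(t)=w(t,0),\qquad w_-=(1+\delta)Q(x+\pi-\delta t),\qquad q=w-W\one_{x>0}-w_- .
\]
Thus $q$ is the deviation from free motion. Let $m_\pm,\kappa_\pm,\xi_\pm,r_\pm$ be the parameters of $q$ on $I_\pm$, and put
\[
X=\sum_\pm\|r_\pm\|_{H^1(I_\pm)}^2+\int_{|x|>2\pi}(w_x^2+w),\qquad d=\delta t+\xi_--\xi_+ .
\]

\subsection{Estimates on the compactons}

\begin{prop}\label{prop:bulk}
Suppose that $\alpha\le4a$ on $[0,T]$, where $T\le K\tau$. Then for $t\le T$,
\begin{gather}
X+\Big|\int_0^\infty\fe\Big|\lesssim\frac{\delta^2\bar t^{\,3}}{\ell^2},\qquad|m_\pm|\lesssim a\bar t,\qquad|\kappa_\pm|+|\xi_\pm|\lesssim\frac{\delta\bar t^{\,5/2}}\ell,\label{bulk1}\\
\|r_+\|_{L^2}^2+\int_0^t\|\beta-\kappa_+\|_{L^2(1,5)}^2\,dt'\lesssim a^2\bar t,\label{bulk2}\\
\begin{aligned}
m_\pm&=\pm\frac1{2\pi}\int_0^t\alpha\,dt'+O(\ell^{-2}\delta),\\
\xi_\pm&=\pm\frac1{2\pi}\int_0^t(t-t')\alpha\,dt'+O(\ell^{-1/5}\delta\bar t).
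\end{aligned}\label{bulk3}
\end{gather}
\end{prop}

\begin{proof}
We make the following bootstrap assumptions, which involve only continuous quantities:
\begin{equation}\label{boot}
|m_\pm|\le\delta\ell\rho^3,\qquad|\kappa_\pm|+|\xi_\pm|\le\delta\ell\rho^2,\qquad\sup_{|x|\ge2\pi}w\le\delta\rho^2 .
\end{equation}

\step{The energy} We expand $H+M$ about $w^0=W\one_{x>0}+w_-$. The value at $w^0$ differs from its initial value by $O(\delta^3t^3)$, and the first variation is $1-\one_{I_+}-(1+\delta)\one_{I_-+\delta t}$. The bump in \eqref{data} raises $H+M$ by at most $Ca(0)^2/\sigma$. Since $H+M$ does not exceed its initial value,
\[
\frac12\int_\R(q_x^2-q^2)+\int_{|x|>2\pi}w\le(1+\delta)\int_0^{\delta t}q+2\pi\delta m_-+C\delta\bar ta .
\]
We have $|q(t,0)|\le5a$, so the integral on the right is at most $5\delta ta+(\delta t)^{3/2}\|q_x\|_{L^2}$. Apply Lemma~\ref{lem:coer} on $I_\pm$. By \eqref{vac}, the terms at the outer endpoints are bounded by a small multiple of $X$ plus $C|\xi_\pm|^3$. Using \eqref{boot}, we obtain
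\begin{equation}\label{Xbound}
X\lesssim\delta\bar ta+\sum_\pm\big(\delta|m_\pm|+m_\pm^2+a|\xi_\pm|\big).
\end{equation}
In particular $X\lesssim\delta^2\ell^2\rho^3$, and so $w\lessapprox\delta^{4/3}\rho^2$ for $|x|\ge2\pi$.

\step{The parameters} Put $\nu=\delta\ell^2$. On $I_+$ we have $v=q+w_-$. There $w_-$ is supported in $[0,\delta t]$, is $O(\delta^2t^2)$, and has $H^1$ norm $O((\delta t)^{3/2})$. Thus $v$ has size $(\nu,\rho(t))$ on $[0,t]\times I_+$, and its parameters are those of $q$ up to $O(\delta^3t^3)$.

For the rear wave we use its own frame and rescale its speed to $1$. The perturbation is then $(w-w_-)/(1+\delta)$ on $I_-+\delta t$, and it has the same size. Shifting the interval back to $I_-$ changes $m$ by $O(\delta t\nu\rho^2)$, changes $\kappa$, $\xi$ and $\|r\|_{L^2}$ by $O(\delta t\nu\rho^{3/2})$, and changes the endpoint values by $O(\nu^{9/8}\rho^2)$. Hence Lemma~\ref{lem:mod} gives
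\begin{equation}\label{params}
\begin{gathered}
2\pi m_\pm=\pm\int_0^t\alpha+O\big(a(0)\sigma+\nu^{9/8}\rho^2\bar t\big),\\
|\kappa_\pm|+\Big|\xi_\pm-\int_0^tm_\pm\Big|\lesssim\int_0^t\|r_\pm\|_{L^2}+a\bar t+\nu^{9/8}\rho^{3/2}\bar t .
\end{gathered}
\end{equation}
Let $X_*=\sup_{[0,t]}X$. We get $|m_\pm|\lesssim a\bar t$ and $|\kappa_\pm|+|\xi_\pm|\lesssim\bar tX_*^{1/2}+\delta\bar t^{\,5/2}/\ell$. Then \eqref{Xbound} gives $X_*\lesssim\delta\bar ta+a\bar tX_*^{1/2}$, so $X_*\lesssim\delta\bar ta$. This improves \eqref{boot} and proves \eqref{bulk1}; the bound for $\int_0^\infty\fe$ follows from \eqref{B0id}.

\step{The radiation} Apply Proposition~\ref{prop:virial} on $[0,t]\times I_+$. Here $\mc E(0)=0$ and $\mc E(t)\gtrsim v_R^{3/2}$, so $\mc E(t)$ absorbs $v_R^2+|\xi v_R|$ up to $O(|\xi|^3)$. The initial term is $O(a(0)^2\sigma)$, and $v_L=\alpha$. This proves \eqref{bulk2}, and also that $\int_0^t\|r_+\|_{L^2}^2\lesssim\delta^2$.

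On $I_-$ we have $v=q+\delta W-\delta tW'+O_{H^1}(\delta^{4/3})$, so $v$ has size $(\nu,1)$. Its parameters satisfy $|\kappa|\lesssim\delta$ and $|\xi|\lesssim\delta\tau$, while $v_R\lesssim\delta/\tau$ and $|\mc E|\lesssim\delta^2$. Proposition~\ref{prop:virial} gives $\int_0^t\|r_-\|_{L^2}^2\lesssim\delta^2$.

The first line of \eqref{bulk3} is contained in \eqref{params}. So is the second when $\bar t\ge\tau^{4/5}$, because $\int_0^t\|r_\pm\|_{L^2}\lesssim\delta t^{1/2}$. When $\bar t\le\tau^{4/5}$, both $\xi_\pm$ and the integral are $O(\ell^{-1/5}\delta\bar t)$.
\end{proof}

\subsection{The neck}

\begin{prop}\label{prop:neck}
In the setting of Proposition~\ref{prop:bulk}, suppose that $\alpha\ge a/\ell$ on $[t_1,t_2]\subset[0,T]$. Then
\[
\frac{\ell^2}2\big(\alpha(t_2)-\alpha(t_1)\big)=\int_{t_1}^{t_2}d\,dt+O\big(\ell^{-1/9}\delta\bar t_2^{\,2}\big).
\]
\end{prop}

\begin{proof}
By summing a geometric series we may assume that $\bar t_2\le2\bar t_1$. We freeze $\bar t=\bar t_1$ and $a=a(t_1)$, and introduce a slope and a length,
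\[
\mu=\delta\bar t,\qquad\lambda=\ell^{-3/2}\bar t .
\]
Then $\lambda\lesssim\ell^{-5/6}$ and $a=\ell^{-1/2}\mu\lambda=\delta\ell\lambda^2$.

\step{The shape of the neck} Let $p_+=-\xi_+$ and $p_-=-\xi_--\delta t$. Then $p_+-p_-=d$ and $|p_\pm|\lesssim\mu$. Since $q=r_\pm+\kappa_\pm W-\xi_\pm W'$ on $I_\pm$, with $|\kappa_\pm|\lesssim|m_\pm|+X^{1/2}\lesssim\delta$, the bound \eqref{bulk1} gives
\begin{equation}\label{slope}
\int_{0<\pm x<2\lambda}|v_x-p_\pm|^2\lesssim\ell^{-1/2}\mu^2\lambda .
\end{equation}
Hence $|v-\alpha|\lesssim\mu\sqrt{\lambda|x|}$ and $|v|\lesssim\mu\lambda$ for $|x|\le2\lambda$.

Let $h(t)$ be the average of $v$ against a fixed smooth bump of width $\ell^{-10}\lambda$ at the origin. Then $|h-\alpha|\lesssim\ell^{-3}\alpha$, and \eqref{flux} gives $|\dot h|\lessapprox\mu$. Put
\[
u=\sqrt w,\qquad\tilde u=\sqrt{h+W},\qquad u_0=\sqrt{a+W}.
\]
Because $\mu\lambda^{1/2}h^{-3/4}\lessapprox\delta^{1/4}$, we have
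\begin{equation}\label{close}
|w-\tilde u^2|=|v-h|\lesssim\ell^{-3}\tilde u^2\qquad\text{for }|x|\le2\lambda .
\end{equation}
In particular $w>0$ there. By \eqref{bulk1} we also have $|v|\le W/2$ on $[2\lambda,5]$.

In this proof $\chi$ denotes an even smooth cutoff at scale $\lambda$, equal to $1$ for $|x|\le\lambda$ and to $0$ for $|x|\ge2\lambda$. Set
\[
S=\int\frac{\chi^2}{u_0}=\sqrt2\,\ell+O(\log\ell),\qquad\mc A^2=\int\chi^2\tilde u\beta^2 .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{sup}
\int\chi|\beta|\lesssim\ell^{1/2}\mc A,\qquad\|\chi v_x\|_{L^\infty}\lesssim\mu+\ell^{1/2}\mc A .
\end{equation}

\step{A smoothing estimate} We claim that
\begin{equation}\label{kato}
\int_{t_1}^{t_2}\mc A^2\,dt\lesssim\ell^{-1/4}\mu^2\bar t .
\end{equation}
Let $\psi$ be a logarithmic cutoff, equal to $1$ for $|x|\le\delta^{1/4}\lambda$ and to $0$ for $|x|\ge\delta^{1/8}\lambda$, with $|x\psi'|\lesssim1/\ell$. We use the weight
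\[
\phi_x=\chi^2(1+\gamma\psi)/\tilde u,
\]
where $\gamma=\gamma(h)$ is chosen so that $\int\phi_x=S$. As $\int\psi/\tilde u\sim\ell$ and $a/\ell\lesssim h\lesssim a$, we have $|\gamma|\lesssim\ell^{-1}\log\ell$ and $|\gamma'|\lesssim(h\ell)^{-1}$.

The derivative $\partial_h\phi$ vanishes for $|x|\ge2\lambda$. It is $O(1/h)$ everywhere, and $O(x^{-2})$ for $|x|\ge\delta^{1/8}\lambda$. By \eqref{slope} and \eqref{sup},
\[
\int|\phi_t\fe|\lessapprox\frac{\delta^{1/8}\mu\lambda}h(\mu^2+\mc A^2)+\delta^{-1/4}\frac{\mu^3}\lambda\lessapprox\delta^{1/8}(\mu^2+\mc A^2).
\]
By \eqref{bulk1} and \eqref{slope}, $|\int\phi\fe|\lesssim\ell\mu^2\lambda=\ell^{-1/2}\mu^2\bar t$.

In view of \eqref{rel}, it remains to show that $\mc D_\phi\ge2\mc A^2-C\ell^{-1/4}\mu^2$. The first term of $\mc D_\phi$ is $(3+o(1))\mc A^2$, and the second is $O(\mu\lambda^2\mc A)$. In the third, our choice of weight produces a cancellation:
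\[
2\phi_{xx}w+\phi_xw_x=2\gamma\psi'\tilde u+2\phi_{xx}(v-h)+\phi_xv_x+2(\chi^2)'\tilde u .
\]
Multiply by $v_x\beta$ and integrate. By \eqref{slope}--\eqref{sup}, the first three terms contribute at most
\[
C\big(|\gamma|\ell^{-1/2}+\ell^{-5/2}+\mu\lambda^{1/2}h^{-3/4}\big)\mc A\,(\mu+\ell^{1/2}\mc A)\le o(1)\mc A^2+\ell^{-1}\mu^2 .
\]
In the last we write $\beta=v_{xx}+v$ and integrate by parts on each side of the origin. This gives
\[
-\sum_\pm\int_{\pm x>0}\big((\chi^2)'\tilde u\big)_x(v_x^2-p_\pm^2)+O(\mu^2\lambda^2)=O(\ell^{-1/4}\mu^2),
\]
by \eqref{slope}. The claim follows.

\step{The balance of $u$} Choose a smooth $\zeta$, equal to $1$ for $x\le1$ and to $0$ for $x\ge5$, such that $\int\zeta'\sqrt W=0$. Let
\[
\Gamma(x)=\zeta(x)\int_{-\infty}^x\frac{\chi^2}{u_0}.
\]
On $\supp\Gamma$ we have $w>0$ and $u_t+(u\beta)_x=0$. Therefore
\begin{equation}\label{balance}
\frac d{dt}\int\Gamma u=\int\chi^2\beta+\int\chi^2\Big(\frac u{u_0}-1\Big)\beta+S\int\zeta'u\beta .
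\end{equation}
The first term on the right equals $\int\chi^2v-(\chi^2)'v_x=d+O(\ell^{-1/4}\mu)$.

For the second, note that $|u/u_0-1|\lesssim(a+\mu\sqrt{\lambda|x|})/u_0^2$. Hence $\int\chi^2|u/u_0-1|^2/\tilde u\lesssim\log\ell$. By \eqref{kato}, the time integral of this term is $O(\ell^{-1/8}\sqrt{\log\ell}\,\mu\bar t)$.

For the third, the choice of $\zeta$ gives
\[
\int\zeta'u\beta=\int\zeta'u(\beta-\kappa_+)+\kappa_+\int\zeta'(u-\sqrt W).
\]
By \eqref{bulk1} and \eqref{bulk2}, the time integral of the third term is $O(\ell a\bar t)=O(\ell^{-1/3}\mu\bar t)$.

It remains to evaluate $\int\Gamma u$. For $x\ge2\lambda$ we have $\Gamma=S\zeta$ and
\[
u-\sqrt W=\frac{r_+}{2\sqrt W}+\frac{\kappa_+}2\sqrt W-\xi_+(\sqrt W)'+O\Big(\frac{v^2}{x^3}\Big).
\]
We integrate these four terms against $\zeta$ over $[2\lambda,5]$.
\begin{itemize}
\item The first gives $O(\lambda^{-1/2}\|r_+\|_{L^2})=O(\ell^{3/4}a)$.
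\item The second gives $O(|m_+|+\|r_+\|_{L^2})=O(\ell^{2/3}a)$.
\item The third gives $\xi_+\sqrt{W(2\lambda)}=O(\mu\lambda)$, again by the choice of $\zeta$.
\item The fourth gives a quantity $\lessapprox\delta^2\rho^2$.
\end{itemize}
For $|x|\le2\lambda$ we have $|u-\sqrt{\alpha+W}|\lesssim\mu\sqrt{\lambda/|x|}$. Altogether,
\[
\int\Gamma u=P(\alpha)+\text{const}+O(\ell^{-1/4}\mu\bar t),\qquad P(\alpha)=\int_{|x|\le2\lambda}\Gamma\sqrt{\alpha+W}.
\]
For $a/\ell\le\alpha\lesssim a$,
\[
P'(\alpha)=\frac12\int_{|x|\le2\lambda}\Gamma\Gamma'+O(\ell\log\ell)=\frac{S^2}4+O(\ell\log\ell)=\frac{\ell^2}2+O(\ell\log\ell).
\]
Integrating \eqref{balance} in time completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lifted}(i)}
Let $\eta=\ell^{-1/9}$ and $\bar s=s+\sigma/\tau$, and put
\[
y(s)=\frac\tau{\pi\delta}\alpha(\tau s),\qquad\Delta(s)=s-\int_0^s(s-s')y(s')\,ds' .
\]
Then $\alpha/a=2y/\bar s^2$, and this ratio equals $1$ at $s=0$. Suppose that $y\le2\bar s^2$ up to some time. By Proposition~\ref{prop:neck} and \eqref{bulk3},
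\begin{equation}\label{ode}
y(s_2)-y(s_1)=\int_{s_1}^{s_2}\Delta+O(\eta\bar s_2^2)\qquad\text{if } y\ge\frac{\bar s^2}{2\ell}\text{ on }[s_1,s_2].
\end{equation}
Since $\Delta\le s$, this implies $y\le(1+C\eta)\bar s^2$. By continuity, the hypothesis $\alpha\le4a$ holds on all of $[0,K\tau]$.

Let $[0,s_0]$ be the maximal subinterval of $[0,K]$ on which $y\ge\bar s^2/(2\ell)$. The function $Y$ satisfies \eqref{ode} without error, so Gronwall's inequality gives
\[
y=Y+\tfrac12(\sigma/\tau)^2+O(\eta\bar s^2)\qquad\text{on }[0,s_0].
\]
We have $Y\gtrsim s^2(s_*-s)$ on $[0,s_*]$ and $Y'(s_*)<0$. Hence $s_0=s_*+O(\eta)$, and $\Delta(s_0)$ and $\Delta'(s_0)$ are negative. As $\Delta''=-y\le0$, it follows that $\Delta<0$ on $[s_0,K]$. Then \eqref{ode} shows that $y\lesssim\eta$ there. Thus $y=Y\one_{s\le s_*}+O(\eta)$ on $[0,K]$.

In the moving frame, define $x_+=\pi+\xi_+$ and $x_-=-\pi+\delta t+\xi_-$. Then $c_+=1+m_++O(\delta^{3/2})$ and $c_-=1+\delta+m_-+O(\delta^{3/2})$. The formulas in (i) follow from \eqref{bulk3}. The bound for $\mc R$ follows from \eqref{bulk1} and
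\begin{equation}\label{taylor}
\|Q(\cdot-\xi)-Q+\xi Q'\|_{H^1}\lesssim|\xi|^{3/2}.
\end{equation}
This proves (i).\qed

\section{Separation of the compactons}\label{sect:sep}

\subsection{The flux through a gap}
The function $\bar w=\frac12(|x|-1)_+^2$ models two edges separated by a gap. For a Lipschitz function $\psi$ let
\[
\Phi_\psi(w)=-\int2\psi'ww_x+\psi\big(\tfrac52w_x^2+w\big).
\]
This is $\int\psi\fj$ without the term $\frac32w^2$. What matters in the next lemma is that the constant is less than $\frac32$.

\begin{lem}\label{lem:gap}
For each $z>0$ there is a Lipschitz function $\psi\ge0$ with $\int\psi=1$, supported in a bounded interval $J\supset[-1,1]$, such that $\Phi_\psi(w)\le1.49\,z$ whenever
\[
w\ge0,\qquad\frac12\int_J(w-\bar w)_x^2+\int_{-1}^1w\le z .
\]
\end{lem}

\begin{proof}
Let $v=w-\bar w$, continued by constants outside $J$, and let $P=\|v_x\|_{L^2}\le\sqrt{2z}$.

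\step{The case $z\le0.9$} Take $\psi=(1-|x|)_+$. On $[-1,1]$ we have
\[
w\le\frac12\int_{-1}^1w+\sqrt{\tfrac23}\,P\le\frac z2-\frac{P^2}4+\sqrt{\tfrac23}\,P\le\sqrt{\tfrac{4z}3}.
\]
Therefore $\Phi_\psi\le2\int_{-1}^1w|w_x|\le\sqrt2\,(4z/3)^{1/4}z\le1.481\,z$.

\step{The case $z>0.9$} Take $\psi=\frac n2(|x|+n)^{-2}$, where $n\ge2$ is a real parameter. Let $\varsigma=2\bar w''-1$ and $v_0=v(0)\ge0$. The flux of $\bar w$ vanishes, so after an integration by parts the functional becomes
\[
\Phi_\psi=v_0\int\psi\varsigma+\int(k-2v_0\psi')v_x-\int2\psi'(v-v_0)v_x+\tfrac52\psi v_x^2 .
\]
Here $k$ is odd, and $k=-2\psi'\bar w-3\psi\bar w'+\int_x^\infty\psi\varsigma$ for $x>0$. Cutting $\psi$ off at $|x|\sim N$ and normalizing changes this expression by $O_z(N^{-1/2})$. So it suffices to bound it by $1.46\,z$.

Hardy's inequality gives $\int_0^\infty(v-v_0)^2(x+n)^{-4}\le\frac49\int_0^\infty v_x^2(x+n)^{-2}$. Hence the last integral contributes at most $P^2/(12n)$. We compute $\int\psi\varsigma=\frac{n-1}{n+1}$ and $\|2\psi'\|_{L^2}^2=\frac85n^{-3}$, and
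\[
k=\frac n{n+1}-\frac n{2(x+n)}\quad(0<x<1),\qquad k=\frac{n(n+1)(n+2-x)}{2(x+n)^3}\quad(x>1).
\]
Thus $\|k\|_{L^2}^2\le\frac n{15}+\frac12$, and $\|k\|_{L^2}\le0.48$ when $n=2$. Finally,
\[
v_0\le\frac12\int_{-1}^1w+\frac P{\sqrt6}\le\frac z2+\frac16 .
\]

If $z\le8$ we choose $n=2$ and obtain
\[
\Phi_\psi/z\le\tfrac14+\tfrac1{18z}+0.79z^{-1/2}+0.32z^{1/2}.
\]
The right side is convex in $\log z$, and it is below $1.45$ at $z=0.9$ and $z=8$. If $z\ge8$ we choose $n=\sqrt{2z}\ge4$ and obtain
\[
\Phi_\psi/z\le\Big(\frac12+\frac1{3n^2}\Big)\Big(1+\sqrt{\frac8{5n}}\Big)+\frac2n\sqrt{\frac n{15}+\frac12}+\frac1{6n}.
\]
This is decreasing in $n$, and it is below $1.34$ at $n=4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lifted}(ii)}
Below, $o(1)$ refers to $\delta\to0$. The data \eqref{data} satisfies $H+M^2/(8\pi)=-(\frac\pi2+o(1))\delta^2$. Rescale the solution so that $M=4\pi$, and use the frame of speed $1$ for the rescaled solution. For any $W$ made of two disjoint translates of $Q$ we then have
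\begin{equation}\label{neg}
\int_\R\fe=H+2\pi\le-\delta^2 .
\end{equation}

We start at the time $t_0$ that corresponds to $5\tau$. Choose the centers $x_\pm(t)$ of the compactons in $W$ so that $\xi=0$ on both. By the implicit function theorem this determines continuous functions as long as $\|v\|_{L^\infty}$ is small. Up to time $K\tau$ they agree with the centers of Section~\ref{sect:rebound} within $O(\delta^{3/2})$.

Let $m_\pm$ be the mass parameters of $v$ on the two compactons, write $m=m_+$, and let $G(t)$ be the gap between the supports. Place the origin so that $G(t_0)=[-g_0,g_0]$, and define
\[
g(t)=g_0+\int_{t_0}^tm\,dt',\qquad z(t)=2\pi m^2/g^3 .
\]
By part (i), $m(t_0)\sim\delta$ and $g_0\sim\delta\tau$. We make the bootstrap assumptions
\begin{equation}\label{boot2}
\begin{gathered}
\|v\|_{L^\infty}\le\delta^{1/4},\qquad 0<m\le\min(\delta^{1/3},\ell^{-1/3}g),\\
[-g/2,g/2]\subset G,\qquad w\le m\ \text{ where } W=0 .
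\end{gathered}
\end{equation}
They hold strictly at $t_0$, by \eqref{bulk1}, \eqref{vac} and $\alpha\lesssim\delta/\tau$.

\step{The energy} Mass conservation gives $\int_{W=0}w=-2\pi(m+m_-)$. So \eqref{neg}, Lemma~\ref{lem:coer} and \eqref{vac} yield
\begin{equation}\label{en}
\begin{gathered}
\delta^2+\|v\|_{H^1}^2+\int_{W=0}w\lesssim m^2,\qquad m_-=-m+O(m^2),\\
\sup_{W=0}w\lesssim m^{4/3}+m^2/g=o(m).
\end{gathered}
\end{equation}
We also need the sharp constant near the gap. If $J$ is a neighborhood of $G$ of length $o(1)$, then
\begin{equation}\label{sharp}
\frac12\int_Jv_x^2+\int_Gw\le(1+o(1))\,2\pi m^2 .
\end{equation}
To see this, modify $v$ on each compacton so that it is constant on the part lying in $J$. This changes $v$ by $o(m)$ uniformly. By Lemma~\ref{lem:coer}, the modified function has $B_0\ge-(2\pi+o(1))m^2$. Now use \eqref{neg}.

\step{The centers} We claim that the endpoints of $G$ are $\pm(1+o(1))g$. Let $L$ be a large constant, and let $t_1$ be allowed in \eqref{LEI}. Put $m_1=m(t_1)$ and freeze $W$ at time $t_1$. Suppose that up to a time $t\le t_1+L$ we have $m\le2m_1$, and that the centers have moved by at most $L^2m_1$.

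By \eqref{taylor} and \eqref{en}, the perturbation of the frozen $W$ has size $(CL^2m_1,1)$ on each compacton. Its parameters $\xi$ and $m$ equal $x_\pm(t)-x_\pm(t_1)$ and $m_\pm(t)$ up to $o(m_1)$, and its endpoint values are $o(m_1)$. Moreover $\|r\|_{H^1}\lesssim m_1$ and, by \eqref{B0id}, $|\mc E|\lesssim m_1^2$, with constants independent of $L$.

Proposition~\ref{prop:virial} gives $\int_{t_1}^t\|r\|_{L^2}^2\lesssim m_1^2$. Lemma~\ref{lem:mod} then gives
\[
m(t)=(1+o(1))m_1,\qquad x_\pm(t)-x_\pm(t_1)=\pm\int_{t_1}^tm+O(L^{1/2}m_1).
\]
By continuity these hold for all $t\le t_1+L$. Summing over consecutive intervals of length about $L$, the total error is $O(L^{-1/2}g+L^{1/2}m)$. Since $m=o(g)$ and $L$ is arbitrary, the claim follows.

\step{A narrow gap} We fix absolute constants $z_0\ll1\ll z_1$, and then a small $\epsilon>0$. Let $t_1$ be any time with $z(t_1)\ge z_0$, and write $m_1=m(t_1)$ and $g_1=g(t_1)$. We claim that, as long as $g\le(1+\epsilon)g_1$,
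\begin{equation}\label{step}
m\le(1+\epsilon)^\omega m_1,\qquad\omega=\begin{cases}3/4,&z(t_1)\ge z_1,\\1.499,&z_0\le z(t_1)<z_1.\end{cases}
\end{equation}
Put $\varrho=m_1/\sqrt{g_1}\sim g_1\sqrt{z(t_1)}$. By \eqref{boot2}, $\varrho^3=o(m_1)$. We first find a probability density $\psi$, supported in $|x|\lesssim\varrho$, such that while \eqref{step} holds,
\begin{equation}\label{fluxbound}
\int\psi\fj\le\omega'\,\frac{2\pi m_1^2}{g_1},\qquad\text{with }\omega'=0.6\text{ and }\omega'=1.496\text{ respectively}.
\end{equation}

If $z(t_1)\ge z_1$, take a smooth bump of width $\varrho$. By \eqref{flux},
\[
\int\psi\fj\le\int\psi\big(2W''+3W-1+\tfrac32v\big)v-(2\psi'W+3\psi W'+2\psi'v)v_x .
\]
On $\supp\psi$ we have $W\lesssim\varrho^2$, $|W'|\lesssim\varrho$ and $|2W''+3W-1|\le1+o(1)$. By \eqref{sharp}, we also have
\[
|v|\le\big(\tfrac12+O(\epsilon)\big)2\pi\varrho^2+C\varrho^{1/2}m_1
\]
there. Since $m_1\varrho^{-3/2}\lesssim z_1^{-1/4}$, the flux is at most $(\frac12+O(\epsilon+z_1^{-1/4}))2\pi\varrho^2$, as required.

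If $z_0\le z(t_1)<z_1$, write $w=g_1^2\hat w(x/g_1)$. Note that $g_1=o(1)$, and that the rescaled $W$ is within $O(\epsilon)$ of $\bar w$ in $C^1$ on bounded sets. By \eqref{sharp}, $\hat w$ satisfies the hypothesis of Lemma~\ref{lem:gap} at the level $z(t_1)+O(\epsilon)$. We apply the lemma at a level between $1.001z(t_1)$ and $1.003z(t_1)$, taken from a finite set that depends only on $z_0$ and $z_1$. The term $\frac32w^2$ in the flux contributes $O(g_1^4)$. Rescaling gives \eqref{fluxbound}.

Now let $\Psi=\int_{-\infty}^x\psi$. Then $\frac d{dt}\int\Psi w=\int\psi\fj$, and $\int\Psi w=2\pi(1+m)+o(m_1)$. Since $\dot g=m$, an interval on which $m\ge m_1$ has length at most $\epsilon g_1/m_1$. Therefore $m\le(1+\omega'\epsilon+o(1))m_1$, which proves \eqref{step} by continuity.

We iterate \eqref{step} from $t_0$. At each step $z$ is multiplied by at most $(1+\epsilon)^{2\omega-3}<1$. While $z\ge z_1$ we have $m\lesssim\delta(g/g_0)^{3/4}$ and $g\lesssim m^{2/3}$. These imply $m\lesssim\delta^{1/2}$ and $m/g\lesssim1/\tau$. After that, a bounded number of steps leads to a time at which $z<z_0$. During these steps $m\lesssim\delta^{1/2}$ and $m/g\lesssim m^{1/3}$.

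\step{A wide gap} Let $t_1$ now be this time, and suppose that $m\le2m_1$ on $[t_1,t]$. Use the density $\psi=\frac2g(1-2|x|/g)_+$, which is supported in $G$. Then $\int\Psi w=2\pi(1+m)+O(m^2)$ and $|\Psi_t|\le m\psi$. By \eqref{en}, $w\lesssim m^{4/3}$ on $G$. Hence
\[
\frac d{dt}\int\Psi w\le\int-2\psi'ww_x+\psi w\big(\tfrac32w+m-1\big)\lesssim\frac{m^{8/3}}{g^2}\lesssim m_1^{5/3}\frac{\dot g}{g^2}.
\]
It follows that $m\le(1+Cz_0^{1/3}+o(1))m_1$. For $z_0$ small, the bound $m\le2m_1$ therefore persists, and so does $m/g\lesssim m_1^{1/3}$.

We have improved all the assumptions in \eqref{boot2}, so they hold for all $t\ge t_0$. Moreover $\delta\lesssim m\lesssim\delta^{1/2}$, $\|v\|_{H^1}\lesssim m$ and $|G|\sim g\gtrsim\delta t$. Undoing the scaling proves (ii).\qed

\subsection{Proof of Theorem~\ref{thm:main}}
As $\sigma\to0$, the data \eqref{data} converges in $H^1\cap L^1$ to the value of \eqref{incoming} at $t=0$. By Proposition~\ref{prop:exist} below, there are corresponding solutions which converge, locally uniformly along a subsequence, to an energy solution. They satisfy Theorem~\ref{thm:lifted}. For each fixed $t$ the centers $x_\pm(t)$ are bounded, so they converge along a further subsequence, and then so do $c_\pm(t)$. The bounds for $\mc R$ pass to the limit by weak lower semicontinuity.\qed

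\appendix
\section{Construction of energy solutions}

We combine Kato's smoothing argument~\cite{Kato} with two devices from the theory of thin films: a precursor layer, and an inequality of the type found by Bernis~\cite{Bernis}.

\begin{prop}\label{prop:exist}
For every $0\le w_0\in H^1\cap L^1$ there is an energy solution with data $w_0$. If a sequence of data converges in $H^1\cap L^1$, the solutions can be chosen so that a subsequence converges locally uniformly to an energy solution with the limiting data.
\end{prop}

\begin{proof}
\underline{Regularization.} Let $N$ be large in terms of $\|w_0\|_{H^1\cap L^1}$. For small $\eta>0$ put $\gamma=N\eta^3$, and let $\epsilon$ be small in terms of $\eta$. Consider
\[
w_t+2wb_x+w_xb+\epsilon b_{xx}=0,\qquad b=w_{xx}+w+\gamma w^{-3}.
\]
Its flux is $j+\frac52\gamma w^{-2}+\epsilon b_x$. As data we take $\eta+w_{0,\eta}$, where $0\le w_{0,\eta}\in C_c^\infty$ and $w_{0,\eta}\to w_0$ in $H^1\cap L^1$. This is a semilinear fourth order parabolic equation. It has a smooth solution for as long as $w-\eta$ is bounded in $H^1$ and $w$ is bounded away from zero.

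Define
\[
e_\eta=\tfrac12w_x^2-\tfrac12(w-\eta)^2+\Pi,\qquad\Pi=\tfrac\gamma2w^{-2}+Nw-\tfrac32N\eta\ge N\frac{(w-\eta)^2}w .
\]
Then $\frac d{dt}\int e_\eta=-\epsilon\int b_x^2$, and initially $\int e_\eta\lesssim_{w_0}N$. While $w\le N$ we have $e_\eta\ge\frac12(w_x^2+\Pi)\ge|w_x|\sqrt\Pi$. This bounds $w$ from above by $C_{w_0}N^{1/3}<N$, and from below by a positive constant depending on $\eta$. So the solution is global, and $w-\eta$ is bounded in $H^1$ uniformly in $\eta$.

\step{Local smoothing} Pairing $b_x$ with $w_x$ shows that $\|w_{xx}\|_{L^2([0,T]\times\R)}\lesssim_{\eta,T}\epsilon^{-1/4}$. So in the local energy identity, the terms containing $\epsilon$ are non-positive or $O_\eta(\epsilon^{1/4})$. We choose $\epsilon$ so that the latter tend to zero with $\eta$.

The terms containing $\gamma$ add the following to \eqref{Qphi}:
\[
\int\phi_x\big(\gamma^2w^{-5}+2\gamma w^{-1}+9\gamma w^{-3}w_x^2\big)-2\gamma\phi_{xxx}w^{-1}.
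\]
The last term tends to zero, because $\gamma w^{-2}$ is bounded in $L^1_{\rm loc}$. The fluxes at $x=+\infty$ are $O(\eta)$. Thus, for each weight,
\begin{equation}\label{approx}
\Big[\int\phi e_\eta\Big]_{t_1}^{t_2}+\iint\mc Q_\phi+\phi_x\gamma^2w^{-5}\le\iint\phi_te_\eta+N\phi_x\big(j+\tfrac52\gamma w^{-2}\big)+o(1).
\end{equation}

Let $\zeta\in C_c^\infty$. Writing $w^{-1/2}w_x=2(w^{1/2})_x$ and integrating by parts gives
\[
\int\zeta^4w^{-1/2}w_x^4\lesssim\int\zeta^4w^{3/2}w_{xx}^2+|\zeta'|^4w^{7/2}.
\]
If $\phi_x=\zeta^4$, this and Young's inequality yield
\[
\int\mc Q_\phi\ge\int\zeta^4ww_{xx}^2-C\|\zeta\|_{C^1}^4-o(1).
\]
So \eqref{approx} bounds $ww_{xx}^2+w^{-1/2}w_x^4+\gamma^2w^{-5}$ in $L^1_{\rm loc}$. Taking $\zeta$ of size $L^{-1/4}$ on $[L,2L]$, it also gives
\begin{equation}\label{tight}
\int_{2L}^\infty e_\eta(t)\le\int_L^\infty e_\eta(0)+Ct/L+o(1).
\end{equation}

\step{The limit} Denote the approximations by $w^\eta$. Their time derivatives are bounded in $L^2_{\rm loc}H^{-2}_{\rm loc}$, so a subsequence converges locally uniformly to some $w\ge0$.

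On compact subsets of $\{w>0\}$ the functions $w^\eta_{xx}$ are bounded in $L^2$, so $w^\eta_x$ converges strongly there. On the set $\{w^\eta\le h\}$, the local integral of $(w^\eta_x)^4$ is $O(h^{1/2})$. Hence $w^\eta_x\to w_x$ in $L^3_{\rm loc}$. Also $\gamma(w^\eta)^{-2}=\gamma^{1/5}(\gamma^2(w^\eta)^{-5})^{2/5}\to0$ in $L^1_{\rm loc}$. Therefore $w$ solves \eqref{weq} and has property (2) of Definition~\ref{df:sol}.

By \eqref{tight}, after a further extraction $\int\phi e_\eta\to\int\phi(e+Nw)$ at time $0$ and at almost every time. At every time we have lower semicontinuity, also for $\phi=1$. Any weak limit of $\sqrt{w^\eta}\,w^\eta_{xx}$ equals $\sqrt w\,w_{xx}$ on $\{w>0\}$. So the terms of $\mc Q_\phi$ that are linear in $w_{xx}$ converge, and the quadratic term is lower semicontinuous. We pass to the limit in \eqref{approx} and subtract $N$ times the equation tested against $\phi$. This gives \eqref{LEI}. The bound $H(w(t))\le H(w_0)$ follows from the decay of $\int e_\eta$ and the conservation of mass.

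The solutions so obtained inherit the local smoothing bounds and \eqref{tight}, uniformly along a convergent sequence of data. The same passage to the limit proves the second assertion.
\end{proof}

\end{document}
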